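# The Pierce–Birkhoff conjecture fails in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a continuous piecewise polynomial function on $\mathbb R^4$ that is not a finite max-min of polynomials, or even of smooth functions. The smallest dimension previously reported for a counterexample was five. We also construct a counterexample on $\mathbb R^5$ with only two polynomial pieces. It follows that, over every real closed field, the Connectedness conjecture of Lucas, Madden, Schaub and Spivakovsky is false for $n\ge4$, and Madden's Separation conjecture is false for $n\ge5$.

## 1. Introduction

Let $R$ be a real closed field and $A=R[x_1,\dots,x_n]$. A function $f:R^n\to R$ is *piecewise polynomial* if $R^n$ has a finite cover by closed semialgebraic sets, on each of which $f$ agrees with a polynomial. We call these polynomials the *pieces* of $f$. The **Pierce–Birkhoff conjecture** asserts that every such function has the form $\max_i\min_j\varphi_{ij}$, with finitely many $\varphi_{ij}\in A$.

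For $\alpha,\beta$ in the real spectrum $\operatorname{Sper}A$, the *separating ideal* $\langle\alpha,\beta\rangle$ is generated by all $g$ with $g(\alpha)\ge0\ge g(\beta)$ [Mad]. The **Connectedness conjecture** [LMSS1] asserts that if $g_1,\dots,g_s\notin\langle\alpha,\beta\rangle$, then $\alpha$ and $\beta$ lie in the same connected component of $\{g_1\cdots g_s\ne0\}$. The case $s=1$ is Madden's **Separation conjecture**.

### Previous results

Mahé [Mah] proved the Pierce–Birkhoff conjecture for $n\le2$. For other regular rings of dimension two, see [W] and [LMSS2].

Lucas, Madden, Schaub and Spivakovsky [LMSS1] showed that Connectedness implies Pierce–Birkhoff, and that Separation is equivalent to Pierce–Birkhoff for functions with two pieces. They proved that subsets of an orthant of $\operatorname{Sper}A$ defined by linear equations and strict inequalities on the valuations of the coordinates are connected. They deduced the Connectedness conjecture when $\alpha$ or $\beta$ is monomial.

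Lucas, Schaub and Spivakovsky [LSS] treated separating ideals of height at most two and, over $\mathbb R$, pairs of complexity one in dimension three. Lai and Lim [LL] proved the Pierce–Birkhoff conjecture for hyperplane partitions.

In September 2026, Lai, Lim and Ren [LLR] disproved the Pierce–Birkhoff conjecture. Their paper proves a counterexample with $n=30$, built from forty quadratic forms. It also reports further counterexamples without describing them. The smallest has $n=5$ and is reported as verified in Lean. Their paper makes no claim about the Separation conjecture, and I know of no earlier counterexample to it.

### New results

**Theorem A.** *There is a piecewise polynomial function $f:\mathbb R^4\to\mathbb R$, defined over $\mathbb Q$, that is not a finite max-min of polynomials. In fact, on no neighbourhood of the origin is $f$ a finite max-min of $C^\infty$ functions.*

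**Theorem B.** *There are a polynomial $g$ in five variables, with rational coefficients, and a union $U$ of connected components of $\{g>0\}\subset\mathbb R^5$, with the following property. The function equal to $g$ on $U$ and to $0$ elsewhere is not a finite max-min of polynomials.*

**Corollary C.** *Over every real closed field, the Pierce–Birkhoff and Connectedness conjectures are false for all $n\ge4$, and the Separation conjecture is false for all $n\ge5$.*

This leaves $n=3$ as the only undecided dimension of the Pierce–Birkhoff conjecture. I do not settle that case, nor the Separation conjecture for $n=3,4$.

Three ideas used below appear in [LLR]:

- keeping a minimum of polynomials on only part of its positivity set;
- scaling to discard terms of high degree;
- testing at a general point of an irreducible locus whose low-degree equations are known.

The determinantal equations of monomial space curves go back to Herzog [H], and such curves are used to study separating ideals in [LSS]. The new ingredient in Theorem A is an interpolation argument on the syzygy of such a curve. In Theorem B it is the configuration of 27 lines on a cubic surface.

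## 2. Two elementary lemmas

**Lemma 1.** *Let $G_1,\dots,G_r$ be real polynomials, let $\Omega=\{G_1>0,\dots,G_r>0\}\subset\mathbb R^n$, and let $U$ be open and closed in $\Omega$. The function $f$ equal to $\min_iG_i$ on $U$ and to $0$ elsewhere is piecewise polynomial.*

*Proof.* The set $U$ is a union of components of $\Omega$, so it is semialgebraic. Its boundary lies in $\overline\Omega\setminus\Omega$, where $\min_iG_i=0$. Thus $f=0$ on the closed set $\mathbb R^n\setminus U$, and $f=G_i$ on the closed set $\overline U\cap\{G_i=\min_jG_j\}$. ∎

**Lemma 2.** *Suppose $f=\max_i\min_j\varphi_{ij}$ holds at two points $a$ and $b$. Then some $\varphi=\varphi_{ij}$ satisfies $\varphi(a)\ge f(a)$ and $\varphi(b)\le f(b)$.*

*Proof.* Choose $i$ attaining the maximum at $a$. For this $i$, choose $j$ attaining the minimum at $b$. ∎

## 3. Proof of Theorem A

We build a thin tube around a curve in $\mathbb R^3$, depending on a small parameter $t$. The tube is defined by three inequalities of degree 19, and it has a gap. No polynomial of degree at most 19, with coefficients in $\mathbb R[t]$, will separate two suitable arcs on opposite sides of the gap. Rescaling by a power of $t$ then removes the degree restriction.

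### 3.1. A monomial curve

Let $V$ be the space of polynomials in $\mathbb R[x,y,z]$ of degree at most 19. It contains
$$Q_1=x^9z^{10}-y^{19},\qquad Q_2=x^{10}y^9-z^{10},\qquad Q_3=y^{10}-x^{19},$$
and these satisfy
$$Q_1+x^9Q_2+y^9Q_3=0.\tag{1}$$
All three vanish on the analytic curve
$$\gamma(s)=\bigl(1+s,\ (1+s)^{190/100},\ (1+s)^{271/100}\bigr).$$
Put
$$N=\dim V-3=\binom{22}{3}-3=1537,\qquad W=V+x^9V+y^9V.$$

**Lemma 3.**

(a) *$V$ has a basis $Q_1,Q_2,Q_3,b_0,\dots,b_{N-1}$ with $b_j(\gamma(s))=s^j+O(s^N)$.*

(b) *There are $E_1,E_2\in W$, with rational coefficients, such that*
$$E_1(\gamma(s))=s^N+O(s^{2N+1}),\qquad E_2(\gamma(s))=s^{2N}+O(s^{2N+1}).$$

*Proof.* Give the monomial $x^iy^jz^h$ the weight $w=100i+190j+271h$. Its restriction to $\gamma$ is $(1+s)^{w/100}$. Call a monomial *reduced* if it is divisible by none of $x^{19}$, $y^{19}$, $x^{10}y^9$.

We first show that distinct reduced monomials have distinct weights. Exactly $19^2-9\cdot10=271$ pairs $(i,j)$ occur in reduced monomials. The substitutions
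$$x^{19}\to y^{10},\qquad y^{19}\to x^9z^{10},\qquad x^{10}y^9\to z^{10}$$
preserve weight and decrease $i+j$. So every monomial has the same weight as some reduced monomial. Since $\gcd(100,271)=1$, all residues modulo 271 occur as weights. The 271 pairs therefore give 271 different residues $100i+190j$. Hence the weight of a reduced monomial determines $(i,j)$, and then $h$.

For distinct rational numbers $\mu_1,\dots,\mu_r$, the matrix with entries $\binom{\mu_a}{j}$, where $1\le a\le r$ and $0\le j<r$, is invertible by Vandermonde's formula. Consequently, rational linear combinations of any $r$ distinct reduced monomials realize along $\gamma$ every rational Taylor expansion modulo $s^r$.

(a) The space $V$ contains exactly three non-reduced monomials. Up to sign, each $Q_i$ is one of them minus a reduced monomial. So $Q_1,Q_2,Q_3$ and the $N$ reduced monomials of $V$ form a basis. Apply the preceding paragraph with $r=N$.

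(b) There are $\binom{31}{3}=4495$ monomials of degree at most 28. Such a monomial belongs to $W$ unless $i,j\le8$ and its degree is between 20 and 28. This excludes $9^3=729$ monomials. At most $3\binom{12}{3}=660$ monomials of degree at most 28 are non-reduced. So the number of reduced monomials in $W$ is at least
$$4495-729-660=3106\ \ge\ 3075=2N+1.$$
Apply the same paragraph with $r=2N+1$. ∎

### 3.2. The tube and its gap

Define
$$\Phi=E_2-4tE_1+3t^2\in W[t].$$
Choose $m_1,m_2,m_3\in V[t]$, with rational coefficients, such that $\Phi=m_1+x^9m_2+y^9m_3$. Set
$$g_i=Q_i+t^3m_i\in V[t]\qquad(i=1,2,3).$$
By (1),
$$g_1+x^9g_2+y^9g_3=t^3\Phi.\tag{2}$$

We work near the point $o$ with coordinates $(t,x,y,z)=(0,1,1,1)$, and write $s=x-1$. At $(1,1,1)$,
$$\frac{\partial(Q_2,Q_3)}{\partial(y,z)}=\begin{pmatrix}9&-10\\10&0\end{pmatrix}$$
is invertible. Thus $(s,Q_2,Q_3)$ are analytic coordinates near $(1,1,1)$, in which $\gamma$ is the $s$-axis. Likewise, $(t,s,g_2,g_3)$ are analytic coordinates near $o$. On a fixed neighbourhood of $o$ we therefore have
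$$(x,y,z)=\gamma(s)+O\bigl(|t|^3+|g_2|+|g_3|\bigr).\tag{3}$$
With Lemma 3(b), this gives
$$\Phi=(s^N-t)(s^N-3t)+O\bigl(|s|^{2N+1}+|t|^3+|g_2|+|g_3|\bigr).\tag{4}$$

**Lemma 4.** *There is a rational $\varepsilon>0$ such that $s^N\ne2t$ at every point satisfying*
$$0<t<\varepsilon,\qquad |(x,y,z)-(1,1,1)|<\varepsilon,\qquad g_1,g_2,g_3>0.$$

*Proof.* At such a point, all three terms on the left of (2) are positive. Since $\Phi$ is bounded and $x,y$ are close to 1, it follows that $\Phi>0$ and $g_2,g_3=O(t^3)$. If $s^N=2t$, then (4) gives
$$\Phi=-t^2+O(t^{2+1/N}).$$
The implied constant does not depend on $\varepsilon$. For small $\varepsilon$ this contradicts $\Phi>0$. ∎

### 3.3. Two arcs with the same signs

**Lemma 5.** *For each $\lambda\in\{1,3\}$ there is an analytic arc $a_\lambda(\tau)$, with $a_\lambda(0)=o$, along which*
$$t=\tau^N,\qquad s=\lambda^{1/N}\tau+O(\tau^2),\qquad g_1=g_2=g_3=t^6.$$

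*Proof.* Near $o$, the surface $g_2=g_3=t^6$ is parametrized analytically by $(t,s)$. Substitute $t=\tau^N$ and $s=\tau\sigma$. By (2) and (4), uniformly for bounded $\sigma$,
$$g_1-t^6=\tau^{5N}\bigl((\sigma^N-1)(\sigma^N-3)+O(\tau)\bigr).$$
The left side is analytic in $(\tau,\sigma)$, so its quotient by $\tau^{5N}$ is analytic too. At $\tau=0$, this quotient has a simple zero at $\sigma=\lambda^{1/N}$. The implicit function theorem gives the arc. ∎

**Lemma 6.** *Every $P\in V[t]$ has the same sign at $a_1(\tau)$ and at $a_3(\tau)$ for all sufficiently small $\tau>0$.*

*Proof.* The elements
$$g_1-t^6,\quad g_2-t^6,\quad g_3-t^6,\quad b_0,\dots,b_{N-1}$$
of $V[t]$ specialize at $t=0$ to a basis of $V$. They therefore form a basis of $V\otimes\mathbb R(t)$. The first three vanish on both arcs. So on both arcs
$$P=\sum_{j=0}^{N-1}c_j(t)\,b_j,$$
with the same coefficients $c_j\in\mathbb R(t)$.

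By (3) and Lemma 3(a), we have $b_j\sim\lambda^{j/N}\tau^j$ on $a_\lambda$. For each nonzero $c_j$, write $c_j(t)\sim\kappa_jt^{n_j}$ with $\kappa_j\ne0$ and $n_j\in\mathbb Z$. Then
$$c_j(t)\,b_j\sim\kappa_j\,\lambda^{j/N}\,\tau^{Nn_j+j}.$$
The exponents $Nn_j+j$ are pairwise distinct, because they are distinct modulo $N$. The term with the least exponent dominates, and its sign does not depend on $\lambda$. If all $c_j$ are zero, then $P$ vanishes on both arcs. ∎

### 3.4. The function

On $\mathbb R^4$ use coordinates $(t,X,Y,Z)$. For $t\ne0$, relate them to the previous ones by
$$(X,Y,Z)=t^7(x,y,z).$$
Define
$$\begin{aligned}
G_i&=t^{133}\,g_i(t,X/t^7,Y/t^7,Z/t^7)\qquad(i=1,2,3),\\
G_4&=t,\qquad G_5=\varepsilon-t,\\
G_6&=\varepsilon^2t^{14}-(X-t^7)^2-(Y-t^7)^2-(Z-t^7)^2.
\end{aligned}$$
These are polynomials with rational coefficients, since $133=7\cdot19$. Put
$$\Omega=\{G_1>0,\dots,G_6>0\},\qquad U=\Omega\cap\{(X-t^7)^N<2t^{7N+1}\}.$$
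The last inequality says $s^N<2t$. By Lemma 4, $U$ is open and closed in $\Omega$. By Lemma 1, the function
$$f=\begin{cases}\min(G_1,\dots,G_6)&\text{on }U,\\0&\text{elsewhere}\end{cases}$$
is piecewise polynomial.

Let $\alpha(\tau)$ and $\beta(\tau)$ be the points $a_1(\tau)$ and $a_3(\tau)$ in the new coordinates. Both are at distance $O(t)$ from the origin. On both arcs $G_1=G_2=G_3=t^{139}$, and $G_4,G_5,G_6$ exceed this value for small $\tau>0$. Since $s^N/t$ tends to 1 on the first arc and to 3 on the second,
$$f(\alpha(\tau))=t^{139},\qquad f(\beta(\tau))=0.$$

Suppose that $f$ is a finite max-min of $C^\infty$ functions near the origin. By Lemma 2 and finiteness, one of these functions, $\varphi$, satisfies
$$\varphi(\alpha(\tau))\ge t^{139},\qquad\varphi(\beta(\tau))\le0\tag{5}$$
along a sequence $\tau\downarrow0$.

Let $T$ be the Taylor polynomial of $\varphi$ of degree 139 at the origin. On both arcs, $\varphi=T+O(t^{140})$. In $T(t,t^7x,t^7y,t^7z)$, every term of degree at least 20 in $(x,y,z)$ is divisible by $t^{140}$. Deleting these terms leaves some $P\in V[t]$, and $\varphi=P+O(t^{140})$ on both arcs.

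By (5), the element $P-\tfrac12t^{139}$ of $V[t]$ is positive at $a_1(\tau)$ and negative at $a_3(\tau)$ for arbitrarily small $\tau>0$. This contradicts Lemma 6 and proves Theorem A. ∎

## 4. Proof of Theorem B

In this section $x=(x_0,\dots,x_3)$, and the fifth variable is $\theta$.

### 4.1. Cubic surfaces

We use the following classical facts; see [D, Chapter 9].

- A smooth complex cubic surface contains 27 lines. These lines form an unramified covering of the space of smooth cubics.
- Each line meets ten others. These form five pairs, and each pair together with the given line is a plane section of the surface.
- The smooth cubics with no three concurrent lines form a nonempty Zariski open subset $\mathcal C^\circ$, defined over $\mathbb Q$, of the space of cubic forms.
- All 27 lines of the Clebsch diagonal cubic are real. Hence the same holds for all nearby real cubics.

Call the intersection point of two of the lines a *crossing*. For a cubic in $\mathcal C^\circ$, each line carries ten distinct crossings, and there are 135 crossings in all.

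**Lemma 7.** *Let $F\in\mathcal C^\circ$. Let $P\notin(F)$ be a form of degree $j\le9$ that vanishes at all crossings. Then $j=9$, and the divisor of $P$ on $\{F=0\}$ is the sum of the 27 lines, each with multiplicity one. Any two such forms are proportional modulo $F$.*

*Proof.* The form $P$ has ten zeros on each line, so it vanishes on all 27 lines. Its divisor has degree $3j\le27$, which proves the first assertion. The ratio of two such forms has no zeros or poles on the smooth projective surface, so it is constant. ∎

### 4.2. A pencil

Consider the variety of triples $(F,L,L')$, where $F\in\mathcal C^\circ$ and $L,L'$ are distinct meeting lines on $\{F=0\}$. It is an open subset of a vector bundle over the irreducible variety of pairs of distinct meeting lines. It is therefore irreducible. Its projection to $\mathcal C^\circ$ is surjective with finite fibres.

Bertini's irreducibility theorem [L, Theorem 3.3.1] implies that, for a dominant morphism from an irreducible complex variety to affine space, the preimage of a general line is irreducible. Rational points of a nonempty Euclidean open set are Zariski dense. So we can choose rational cubic forms $F^{(0)},F^{(1)}$ for which the pencil $F_\theta=F^{(0)}+\theta F^{(1)}$ has two properties:

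1. $F^{(0)}\in\mathcal C^\circ$, and all its lines are real.
2. The following complex curve is irreducible:
$$\mathcal N=\{(\theta,p):F_\theta\in\mathcal C^\circ,\ p\text{ is a crossing of }F_\theta\}.$$

Over $\mathbb Q(\theta)$, the crossings of the generic member form a Galois-stable set of 135 points. Vanishing on this set imposes at most 135 linear conditions over $\mathbb Q(\theta)$. Forms of degree nine modulo $F_\theta$ form a space of dimension
$$\binom{12}{3}-\binom93=136.$$
Clearing denominators, we obtain $H_\theta(x)\in\mathbb Q[\theta,x]$, homogeneous of degree nine in $x$, that vanishes on $\mathcal N$. Moreover, $H_\theta\notin(F_\theta)$ for all but finitely many $\theta$.

After a small rational translation of $\theta$, choose an interval $I=[-\varepsilon,\varepsilon]$, with $\varepsilon>0$ rational, such that for every $\theta\in I$ we have $F_\theta\in\mathcal C^\circ$, all lines of $F_\theta$ are real, and $H_\theta\notin(F_\theta)$. Choose the following real objects, depending analytically on $\theta\in I$:

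- two meeting lines $L_\theta,L'_\theta$ on $\{F_\theta=0\}$;
- a nonzero vector $p(\theta)\in\mathbb R^4$ representing their crossing;
- a linear form $\ell_\theta$ whose plane cuts the surface in three lines, including $L_\theta$ but not $L'_\theta$.

### 4.3. The function

On the hyperplane $\ell_\theta=0$, the form $F_\theta$ is a product of three pairwise non-proportional linear forms. Each of them divides the restriction of $H_\theta$. So on this hyperplane $H_\theta/F_\theta$ is a sextic form, depending continuously on $\theta$. By compactness, there is a rational $c>0$ such that
$$(\varepsilon^2-\theta^2)\,|H_\theta(x)|\le2c\,|F_\theta(x)|\,|x|^6\qquad\text{if }\theta\in I\text{ and }\ell_\theta(x)=0.\tag{6}$$

Define
$$g(\theta,x)=(\varepsilon^2-\theta^2)H_\theta(x)-F_\theta(x)^2-c^2|x|^{12},$$
$$U=\{(\theta,x):g>0,\ |\theta|<\varepsilon,\ \ell_\theta(x)>0\}.$$
When $|\theta|=\varepsilon$, we have $g\le0$. When $\theta\in I$ and $\ell_\theta(x)=0$, inequality (6) gives
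$$g\le-\bigl(|F_\theta(x)|-c|x|^6\bigr)^2\le0.$$
Hence $U$ is open and closed in $\{g>0\}$. By Lemma 1, the function $f$ equal to $g$ on $U$ and to $0$ elsewhere is piecewise polynomial.

### 4.4. There is no max-min representation

Suppose that $f$ is a max-min of finitely many polynomials $P$. Write each of them as $P=\sum_jP_j$, with $P_j$ homogeneous of degree $j$ in $x$.

Each analytic function $\theta\mapsto P_j(\theta,p(\theta))$ either has finitely many zeros in $I$ or vanishes identically. In the second case, $P_j$ vanishes at infinitely many points of the irreducible curve $\mathcal N$, and therefore on all of it. Fix $\theta\in(-\varepsilon,\varepsilon)$ outside the finite zero sets. By Lemma 7:

> $(*)$ If $j\le9$ and $P_j(\theta,p(\theta))=0$, then the restriction of $P_j(\theta,\cdot)$ to the cone $F_\theta=0$ is zero when $j\le8$, and is a constant multiple of $H_\theta$ when $j=9$.

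Identify the cubic surface near the crossing with a slice of this cone by an affine hyperplane through $p(\theta)$. The tangent plane at the crossing is spanned by $L_\theta$ and $L'_\theta$, so it is not the plane $\ell_\theta=0$. Thus $u=\ell_\theta$ is a local equation of $L_\theta$ on the surface. By Lemma 7, $v=H_\theta/\ell_\theta$ is a local equation of $L'_\theta$. The two lines are transverse, so $(u,v)$ are real analytic coordinates.

Let $q(\sigma)$ be the point with $u=v=\sigma$, and put $x(\sigma)=\sigma^4q(\sigma)$. Then
$$F_\theta(x(\sigma))=0,\qquad \ell_\theta(x(\sigma))=\sigma^5,\qquad H_\theta(x(\sigma))=\sigma^{38}.$$
Also $|x(\sigma)|^{12}=O(\sigma^{48})$. As $\sigma\downarrow0$, it follows that
$$f(\theta,x(\sigma))\sim(\varepsilon^2-\theta^2)\sigma^{38},\qquad f(\theta,x(-\sigma))=0.$$
By Lemma 2, one of the polynomials $P$ satisfies
$$P(\theta,x(\sigma))\ge\tfrac12(\varepsilon^2-\theta^2)\sigma^{38},\qquad P(\theta,x(-\sigma))\le0\tag{7}$$
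along a sequence $\sigma\downarrow0$. There are two cases.

*Case 1: $P_j(\theta,p(\theta))\ne0$ for some $j\le9$.* Take the least such $j$. By $(*)$, the components of lower degree vanish on the cone. Hence
$$P(\theta,x(\pm\sigma))\sim P_j(\theta,p(\theta))\,\sigma^{4j}.$$
The two values have the same nonzero sign, contradicting (7).

*Case 2: there is no such $j$.* By $(*)$,
$$P(\theta,x(\pm\sigma))=\kappa\,\sigma^{38}+O(\sigma^{40}),$$
with the same constant $\kappa$ for both signs. The first inequality in (7) forces $\kappa>0$, and the second forces $\kappa\le0$.

Both cases are impossible, which proves Theorem B. ∎

## 5. Proof of Corollary C

Both functions are defined over the real algebraic numbers. For Theorem B, this holds because the connected components of a semialgebraic set defined over $\mathbb Q$ are defined over that field.

Being piecewise polynomial with the given pieces and the given cover is a first-order statement. For each fixed bound on the number and degrees of the $\varphi_{ij}$, so is the nonexistence of a representation $\max_i\min_j\varphi_{ij}$. By the Tarski–Seidenberg principle [BCR, Chapter 5], both functions are counterexamples over every real closed field. Adding unused variables gives counterexamples in all higher dimensions, since a representation would restrict to the original coordinate subspace.

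In each dimension, the Connectedness conjecture implies the Pierce–Birkhoff conjecture [LMSS1, §2]. So Theorem A refutes both for $n\ge4$. The Separation conjecture implies the Pierce–Birkhoff conjecture for functions with two pieces [LMSS1, §1]. So Theorem B refutes it for $n\ge5$. ∎

## References

[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[D] I. Dolgachev, *Classical Algebraic Geometry: A Modern View*, Cambridge University Press, 2012.

[H] J. Herzog, Generators and relations of abelian semigroups and semigroup rings, *Manuscripta Math.* 3 (1970), 175–193.

[L] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

[LL] Z. Lai, L.-H. Lim, Pierce–Birkhoff conjecture is true for splines, arXiv:2507.07976.

[LLR] Z. Lai, L.-H. Lim, J. Ren, Pierce–Birkhoff conjecture is false, arXiv:2609.10420.

[LMSS1] F. Lucas, J. J. Madden, D. Schaub, M. Spivakovsky, On connectedness of sets in the real spectra of polynomial rings, arXiv:math/0601671.

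[LMSS2] F. Lucas, J. J. Madden, D. Schaub, M. Spivakovsky, Approximate roots of a valuation and the Pierce–Birkhoff conjecture, *Ann. Fac. Sci. Toulouse Math.* 21 (2012), 259–342.

[LSS] F. Lucas, D. Schaub, M. Spivakovsky, On the Pierce–Birkhoff conjecture, arXiv:1207.6463.

[Mad] J. J. Madden, Pierce–Birkhoff rings, *Arch. Math.* 53 (1989), 565–570.

[Mah] L. Mahé, On the Pierce–Birkhoff conjecture, *Rocky Mountain J. Math.* 14 (1984), 983–985.

[W] S. Wagner, On the Pierce–Birkhoff conjecture for smooth affine surfaces over real closed fields, *Ann. Fac. Sci. Toulouse Math.* 19, no. S1 (2010), 221–242.
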